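\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}

\title{Nonadaptive One-Sided Testing of Sign Rank\\ and Semialgebraic Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sign rank of a matrix of signs is the least rank of a real matrix with
those signs. We show that sign rank at most $d$ is testable with a number of
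queries polynomial in $d$ and $1/\eps$. Our tester is nonadaptive and
one-sided and makes $\tilde O(d^4/\eps^2)$ queries; we prove that such testers
need $\Omega(d^2/\eps^2)$. The same tester works for every semialgebraic graph
property of dimension $d$. It samples $\tilde O(d^3/\eps)$ vertices, and for
this class of properties the bound is optimal in both $d$ and $\eps$, up to
logarithms. In earlier bounds the exponent of $1/\eps$ grew with the dimension.
\end{abstract}

\section{Introduction}
Consider a table of votes, in which each voter approves or rejects each
proposal. A simple explanation of the table gives every voter and every
proposal a vector in $\R^d$. A positive inner product means approval and a
negative one means rejection. The least $d$ for which such vectors exist is the
\emph{sign rank} of the table. Up to an additive constant, its logarithm is the
unbounded-error communication complexity~\cite{PS86}.

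Many graph classes are described in the same way. Each vertex receives a point
of $\R^d$, and the signs of a fixed list of polynomials in two points decide
whether the two vertices are adjacent. Such a class is called a
\emph{semialgebraic property} of dimension $d$. Examples are interval graphs,
intersection graphs of unit balls in a given dimension, and graphs of bounded
boxicity.

We want to learn whether a large input has such a description by reading a
small part of it. An input is \emph{$\eps$-far} from a property if an $\eps$
fraction of its entries must be changed before it has the property. A
\emph{one-sided tester} queries entries of the input, never rejects an input
with the property, and rejects each $\eps$-far input with probability at least
$2/3$. It is \emph{nonadaptive} if no query depends on an earlier answer.

Alon conjectured that each semialgebraic graph property can be tested with a
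sample of size polynomial in $1/\eps$. Gishboliner and Shapira~\cite{GS17}
proved this, with an exponent that depends on the property and grows with $d$.
Two problems remain after their theorem. What is the correct exponent? And can
the cost be polynomial in the dimension as well, in particular for sign rank?
We settle both.

\subsection{Main results}
Precise definitions are in Section~\ref{sec:background}. The first two theorems
are upper bounds.

\begin{theorem}[Semialgebraic properties]\label{thm:semi}
Fix $r\ge2$. Let $\calP$ be a semialgebraic property of $r$-uniform hypergraphs
of dimension $d$, defined by $m$ polynomials of degree at most $D$. Let
$0<\eps<1$ and $\Lambda=\log(2dmD/\eps)$. There is an integer
\[
t=O\!\left(\frac{d^3\Lambda^3}{\eps}\right)
\]
for which the following hold.
\begin{enumerate}
\item If $G$ is $\eps$-far from $\calP$, then $t$ independent uniform vertices
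of $G$ induce a hypergraph outside $\calP$ with probability at least $9/10$.
\item $\calP$ has a nonadaptive one-sided tester that inspects at most $t$
vertices and makes $O(d^4\Lambda^4/\eps^2)$ queries.
\end{enumerate}
The implied constants depend only on $r$.
\end{theorem}

\begin{theorem}[Sign rank]\label{thm:sign}
For all $d\ge1$ and $0<\eps<1$, sign rank at most $d$ has a nonadaptive
one-sided tester that makes
\[
O\!\left(\frac{d^4\log^4(2d/\eps)}{\eps^2}\right)
\]
queries, whatever the dimensions of the matrix.
\end{theorem}

The next two theorems show that, apart from logarithms, the dependence on
$\eps$ in Theorem~\ref{thm:sign} and the whole sample bound in
Theorem~\ref{thm:semi} are best possible.

\begin{theorem}[Query lower bound]\label{thm:signlower}
Let $d\ge6$ and $0<\eps\le1/8$. For all sufficiently large $N$, every
nonadaptive one-sided tester for sign rank at most $d$ on $N\times N$ matrices
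makes $\Omega(d^2/\eps^2)$ queries.
\end{theorem}

\begin{theorem}[Sample lower bound]\label{thm:semilower}
For all $d\ge3$ and $0<\eps\le1/1280$, there is a semialgebraic graph property
of dimension $d$, defined by $(d/\eps)^{O(1)}$ polynomials of degree one, for
which every one-sided tester must inspect $\Omega(d^3/\eps)$ vertices. This
holds for adaptive testers too.
\end{theorem}

There is also a consequence for each individual property. Gishboliner, Kushnir,
and Shapira~\cite{GKS23} showed that a hereditary graph property that is
infinite and omits some graph cannot be tested from a random induced subgraph
on $o(1/\eps)$ vertices. Semialgebraic properties are hereditary and infinite,
and they omit some graph by Lemma~\ref{lem:cells}. Hence, for \emph{every}
fixed semialgebraic graph property, the required sample size lies between
$\Omega(1/\eps)$ and $O(\log^3(2/\eps)/\eps)$. The exponent is always one.

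\subsection{Previous work and our contribution}
Several notions of rank are known to be testable with a number of queries
polynomial in $d$ and $1/\eps$. For real rank this is due to Krauthgamer and
Sasson~\cite{KS03}, with a sharper bound by Balcan, Li, Woodruff, and
Zhang~\cite{BLWZ19}. Parnas, Ron, and Shraibman~\cite{PRS21} treated Boolean
rank and asked about binary rank. Parnas~\cite{Parnas26} answered their
question, and Bshouty~\cite{Bshouty26} then gave a nonadaptive one-sided tester
with $\tilde O(d^4/\eps^2)$ queries. To our knowledge, no bound polynomial in
$d$ was known for sign rank.

The work closest to ours is that of Gishboliner and Shapira~\cite{GS17}. They
use the regularity lemma of Alon, Fischer, and Newman~\cite{AFN07} to split the
graph into parts such that most pairs of parts are nearly complete or nearly
empty. The number of parts is a power of $1/\eps$ whose exponent grows with the
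dimension, and the sample size inherits this exponent. Fox, Pach, and
Suk~\cite{FPS16} proved a polynomial regularity lemma for semialgebraic
hypergraphs. They applied it to a different testing problem, in which the input
is promised to be semialgebraic. Recent general theorems relate one-sided
testing to containers~\cite{CSY26} and turn graph testers into distance
estimators with polynomial loss~\cite{CS26}. They do not by themselves bound
the cost of testing a semialgebraic property.

When each variable takes one of $K$ values, testing satisfiability is well
studied, beginning with Alon and Shapira~\cite{AS03}. For fixed arity, Blais and
Seth~\cite{BS24} need $\tilde O(K/\eps)$ variables, and bounds polynomial in
$\log K$ and $1/\eps$ are known as well~\cite{FR20}. See~\cite{BCCFM26} for
large arity. These bounds say nothing when the values range over $\R^d$.
Approximation schemes for particular dense problems over the reals, in fixed
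dimension, were given by Cohen-Addad et al.~\cite{CFG24} and by Dorfer et
al.~\cite{DHKMV26}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}lll@{}}
\toprule
Source & Setting & Sampled vertices\\
\midrule
Blais--Seth~\cite{BS24} & $K$ labels & $\tilde O(K/\eps)$\\
Fiat--Ron~\cite{FR20} & $K$ labels & $((\log K)/\eps)^{O(1)}$\\
Gishboliner--Shapira~\cite{GS17} & Semialgebraic graphs & $(1/\eps)^{C(\calP)}$\\
Theorem~\ref{thm:semi} & Semialgebraic graphs and hypergraphs & $\tilde O(d^3/\eps)$\\
\bottomrule
\end{tabular}
\caption{Sample bounds for properties defined by labeling the vertices. Here
and below, $\tilde O$ hides powers of logarithms.}
\end{table}

\subsection{The Upper Bound}
Our starting point is Bshouty's analysis of binary
rank~\cite[Section 3]{Bshouty26}. He encodes a factorization of the sample by a
few sampled positions, their vectors, and a small graph. The encoding can be
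decoded at every row and column of the input. Once the few positions are fixed,
the rest of the sample is still independent and can be used to validate the
result. This is a form of sample compression in the sense of Littlestone and
Warmuth~\cite{LW86}. We meet three new difficulties.

First, no small basis determines the signs. We therefore encode something
weaker. Given points for a sample of $s$ vertices, let $f(u)$ be the fraction
of the sample with which a vertex $u$ is in conflict when $u$ is placed as well
as possible. About $d/\gamma$ sampled vertices, with their points, suffice to
tell $f(u)\le\gamma$ from $f(u)>2\gamma$ for nearly all $u$. This use of two
thresholds follows the margin argument of Schapire, Freund, Bartlett, and
Lee~\cite{SFBL98}.

Second, the encoding contains about $d^2/\gamma$ real numbers, so there are
infinitely many encodings. As in the work of Goldberg and Jerrum~\cite{GJ95},
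we count their behaviors with real algebraic geometry. Each real number costs
about $d$ bits. Validation then has an error of about $d^3/(\gamma s)$. The
encoding is long when $\gamma$ is small, but the vertices in question
contribute only about $\gamma$ each to the mean of $f$. The two effects cancel,
and all scales together contribute $\tilde O(d^3/s)$.

Third, two vertices that both fit the sample may conflict with each other. So
we add vertices one at a time and apply the estimate again after each addition.
Greedy insertion in random order was used for dense problems by Mathieu and
Schudy~\cite{MS08}. Step $s$ loses about $d^3/s^2$, and the losses from step
$t$ onward add up to about $d^3/t$.

\subsection{The Lower Bounds}
For sign rank we use completions, as in~\cite{Bshouty26}. The hard input has a
sparse random set of negative entries. A tester with few queries finds a set of
negative entries that splits into a few forests. We show this by the cycle
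count of Bogdanov and Trevisan~\cite{BT04}. A variant of the polynomial
construction of Alon, Frankl, and R\"odl~\cite{AFR85} then gives a completion of
small sign rank.

For general properties we store about $d^3$ residues in the digits of about
$d^2$ real numbers. An $\eps$ fraction of the vertices each impose one linear
equation on the residues. The equations are far from consistent, but about
$d^3$ random ones can be solved together. A random graph is then used to turn
this system into a graph property.

\section{Background and notation}\label{sec:background}
\subsection{Semialgebraic properties and constraint systems}
Write $[a]=\{1,\ldots,a\}$. For $m,D\ge1$, a function $\R^a\to\{0,1\}$ is
\emph{$(m,D)$-semialgebraic} if its value is determined by the signs, in
$\{-1,0,1\}$, of $m$ real polynomials of degree at most $D$. The rule that
combines the signs is arbitrary.

\begin{definition}
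Let $\Phi:(\R^d)^r\to\{0,1\}$ be $(m,D)$-semialgebraic and symmetric in its $r$
arguments. The \emph{semialgebraic property} defined by $\Phi$ consists of the
$r$-uniform hypergraphs $(V,E)$ for which some map $\lambda:V\to\R^d$ satisfies
\[
\{v_1,\ldots,v_r\}\in E\iff\Phi(\lambda(v_1),\ldots,\lambda(v_r))=1
\]
for all distinct $v_1,\ldots,v_r$. The map need not be injective. We call
$\lambda(v)$ the \emph{label} of $v$.
\end{definition}

We handle matrices and hypergraphs together with the following notion.

\begin{definition}
A \emph{system} of arity $r\ge2$ consists of a finite set $V$ of variables, a
probability distribution $\mu$ on $V$ with full support, and an
$(m,D)$-semialgebraic function $c_{v_1\ldots v_r}:(\R^d)^r\to\{0,1\}$ for each
$(v_1,\ldots,v_r)\in V^r$. The value $1$ means that the constraint is
\emph{violated}. The value must not change when the variables and their labels
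are permuted together, and it must be $0$ when two of the variables coincide.
Put
\[
\opt=\min_{\lambda:V\to\R^d}\ \E_{v_1,\ldots,v_r\sim\mu}\,
c_{v_1\ldots v_r}(\lambda(v_1),\ldots,\lambda(v_r)).
\]
\end{definition}

Let $v_1,v_2,\ldots$ be drawn independently from $\mu$. A \emph{labeling} of the
first $s$ positions is a list $x=(x_1,\ldots,x_s)$ of points of $\R^d$. Two
positions holding the same variable may have different labels. For
$I\subseteq[s]$, let $v_I$ and $x_I$ be the corresponding sublists, and define
\[
\cost(x)=\binom sr^{-1}\sum_{I\subseteq[s],\,|I|=r}c_{v_I}(x_I),
\qquad \opt_s=\min_x\cost(x).
\]
Thus $\opt_s$ is a random variable. All minima in this paper are attained,
because the functions being minimized take finitely many values.

\subsection{Distance and one-sided error}
An $r$-uniform hypergraph $G$ on $n$ vertices is \emph{$\eps$-far} from $\calP$
if at least $\eps n^r$ edges must be added or deleted to reach $\calP$. To form
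its system, take $\mu$ uniform. The constraint on $r$ distinct vertices is
violated when the value of $\Phi$ at their labels disagrees with $G$. Every
labeling defines a member of $\calP$. Hence $\opt$ equals $r!/n^r$ times the
least number of changes, and an $\eps$-far input has $\opt\ge\eps$.

A matrix $M\in\{-1,1\}^{n_1\times n_2}$ has sign rank at most $d$ if there are
$a_i,b_j\in\R^d$ with $M_{ij}\langle a_i,b_j\rangle>0$ for all $i,j$. It is
\emph{$\eps$-far} if at least $\eps n_1n_2$ entries must change to achieve this.
Its variables are the rows and the columns. Each of the two kinds has total
mass $1/2$, spread uniformly. The constraint between row $i$ and column $j$ is
violated when $M_{ij}\langle a_i,b_j\rangle\le0$, and other constraints are never
violated. Here $r=2$, $m=1$, and $D=2$. A small perturbation of any labeling
makes all inner products nonzero and preserves the satisfied constraints. So
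$2\opt$ is the fraction of entries that must change, and an $\eps$-far input has
$\opt\ge\eps/2$.

In both cases one query reveals one constraint, and inputs with the property
have $\opt=0$. A \emph{completion} of a set of answers is an input of the same
size that agrees with them. If the answers have a completion with the property,
a one-sided tester accepts, apart from a set of seeds of probability zero. The
reason is that it runs identically on that completion.

\subsection{Sign patterns and elementary probability}
Given polynomials on $\R^\ell$, group the points by the vector of signs of the
polynomials. A \emph{cell} is a connected component of one of these groups. We
use two results from real algebraic geometry.

\begin{lemma}[Basu, Pollack, and Roy~\cite{BPR05}]\label{lem:cells}
Any $h\ge1$ polynomials of degree at most $D$ on $\R^\ell$ have at most
$\sum_{j=0}^{\ell}\binom hj4^jD(2D-1)^{\ell-1}\le(10hD)^\ell$ cells. In
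particular, they have at most $(10hD)^\ell$ sign vectors.
\end{lemma}

\begin{lemma}[Block elimination~{\cite[Algorithm 14.1 and its analysis]{BPR06}}]
\label{lem:elim}
There is an absolute constant $C_0$ such that the following holds. Given
$h\ge1$ polynomials $p_1,\ldots,p_h$ of degree at most $D$ in
$(y,z)\in\R^d\times\R^\ell$, there are at most $(2hD)^{C_0d}$ polynomials in $z$,
of degree at most $(2D)^{C_0d}$, on each of whose cells the set
\[
\{(\operatorname{sign}p_1(y,z),\ldots,\operatorname{sign}p_h(y,z)):y\in\R^d\}
\]
does not depend on $z$.
\end{lemma}

It matters to us that neither bound in Lemma~\ref{lem:elim} involves $\ell$. We
also use two standard probability estimates.

\begin{lemma}[Chernoff bounds]\label{lem:chernoff}
Let $Z$ count the successes in independent trials, and let $0<\delta\le1$. If
$\E Z\ge\nu$, then $\Pr[Z\le(1-\delta)\nu]\le e^{-\delta^2\nu/2}$. If
$\E Z\le\nu$, then $\Pr[Z\ge(1+\delta)\nu]\le e^{-\delta^2\nu/3}$.
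\end{lemma}

\begin{lemma}[Relative deviations; Vapnik, see~\cite{AST93}]\label{lem:vc}
Let $\calA$ be a family of subsets of $V$ that cuts out at most $\Pi$ subsets of
any set of at most $2n$ elements. Draw $u_1,\ldots,u_n$ independently from $\mu$,
and let $n_A=|\{i:u_i\in A\}|$. With probability at least $1-\delta$, every
$A\in\calA$ satisfies
\[
n\mu(A)-n_A\le2\sqrt{n\mu(A)\ln(4\Pi/\delta)}.
\]
\end{lemma}
Since $2\sqrt{ab}\le\beta a+b/\beta$, the conclusion implies, for every
$\beta>0$,
\begin{equation}\label{eq:vc}
(1-\beta)n\mu(A)\le n_A+\frac{\ln(4\Pi/\delta)}{\beta}.
\end{equation}

\section{A general upper bound}\label{sec:upper}
Fix a system. In this section $s\ge\max\{r,3\}$ and $L=L_s=\ln(smD)$, so $L\ge1$.
The constants $C_1,C_2,\ldots$ depend only on $r$. We write
$\hat\mu(A)=|\{i\le s:v_i\in A\}|/s$.

\subsection{Short descriptions of a labeled sample}
Let $x$ be a labeling of $v_1,\ldots,v_s$. For $u\in V$, $y\in\R^d$, and a set
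$J\subseteq[s]$ of size $r-1$, abbreviate $c(u,y;J)=c_{u\,v_J}(y,x_J)$. The
\emph{insertion cost} of $u$ is
\[
f_x(u)=\min_{y\in\R^d}\binom{s}{r-1}^{-1}\sum_{|J|=r-1}c(u,y;J).
\]
It lies in $[0,1]$ and is defined for every variable, sampled or not. For
$u=v_i$ we may try $y=x_i$. The terms with $i\in J$ then vanish, and each
violated constraint of the sample appears for $r$ values of $i$. Therefore
\begin{equation}\label{eq:empirical}
\frac1s\sum_{i=1}^sf_x(v_i)\le
\frac{r\binom sr}{s\binom{s}{r-1}}\cost(x)\le\cost(x).
\end{equation}
Our goal is a similar bound on the mean of $f_x$ under $\mu$.

A \emph{position list} of length $k\ge1$ is a list $F=(J_1,\ldots,J_k)$ of
$(r-1)$-subsets of $[s]$, with repetitions allowed. Let
$P=J_1\cup\cdots\cup J_k$. For labels $z=(x_i)_{i\in P}$, put
\[
g_{F,z}(u)=\min_{y\in\R^d}\sum_{h=1}^kc(u,y;J_h).
\]
Let $\calA_F$ be the family of all sets $\{u\in V:g_{F,z}(u)>\theta\}$, as $z$
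ranges over all labels and $\theta$ over all nonnegative reals. This family
depends on the sample only through the variables $v_i$ with $i\in P$. It is used
only in the analysis.

\begin{lemma}[Encoding one scale]\label{lem:encode}
Fix the sample, a labeling $x$, and $\beta,\gamma\in(0,1]$. Let
\[
k=\left\lceil\frac{32(r+4)dL}{\beta^2\gamma}\right\rceil.
\]
There are a position list $F$ of length $k$ and a set $A\in\calA_F$ such that
\[
\mu\{f_x>(1+\beta)\gamma\}\le\mu(A)+\frac1s,
\qquad
\hat\mu(A)\le\hat\mu\{f_x>\gamma\}+\frac1s.
\]
\end{lemma}
\begin{proof}
Choose $J_1,\ldots,J_k$ independently and uniformly. Take $z$ from $x$, let
$\theta=(1+\beta/2)\gamma k$, and let $A=\{g_{F,z}>\theta\}$. Call $u$
\emph{misplaced} if $f_x(u)\le\gamma$ and $u\in A$, or if
$f_x(u)>(1+\beta)\gamma$ and $u\notin A$. We bound the probability that a fixed
$u$ is misplaced.

Suppose $f_x(u)\le\gamma$, and let $y$ attain the minimum in $f_x(u)$. The sum
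$\sum_hc(u,y;J_h)$ has mean at most $\gamma k$. By Lemma~\ref{lem:chernoff}, it
exceeds $\theta$ with probability at most $e^{-\beta^2\gamma k/12}\le s^{-2}$.

Suppose instead that $f_x(u)>(1+\beta)\gamma$. For every $y$, the sum has mean
at least $(1+\beta)\gamma k$. Since $\theta\le(1-\beta/4)(1+\beta)\gamma k$, it is
at most $\theta$ with probability at most
$e^{-\beta^2\gamma k/32}\le e^{-(r+4)dL}$. The sum depends on $y$ only through
the vector $(c(u,y;J))_J$, indexed by all $(r-1)$-subsets of $[s]$. By
Lemma~\ref{lem:cells}, there are at most $(10s^{r-1}mD)^d\le e^{(r+2)dL}$ such
vectors. So $u$ is misplaced with probability at most $e^{-2dL}\le s^{-2}$.

The set $W$ of misplaced variables thus satisfies
$\E[\mu(W)+\hat\mu(W)]\le2s^{-2}\le1/s$. Any $F$ with $\mu(W)+\hat\mu(W)\le1/s$
gives both inequalities.
\end{proof}

Although $z$ takes infinitely many values, the family $\calA_F$ has few
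behaviors on a small set.

\begin{lemma}[Counting descriptions]\label{lem:count}
If $F$ has length $k\le s$, then $\calA_F$ cuts out at most $\exp(C_1kd^2L)$
subsets of any set $U$ of at most $2s$ variables.
\end{lemma}
\begin{proof}
The vector $z$ has at most $krd$ coordinates. For each $u\in U$, the values
$c(u,y;J_1),\ldots,c(u,y;J_k)$ are determined by the signs of $km$ polynomials
in $(y,z)$. Hence $g_{F,z}(u)$ is determined by the set of sign vectors that
these polynomials attain as $y$ varies. Lemma~\ref{lem:elim} gives at most
$(2kmD)^{C_0d}$ polynomials in $z$ such that $g_{F,z}(u)$ is constant on each of
their cells.

Collect these polynomials for all $u\in U$. A cell of the whole collection lies
in one cell of each subcollection, so $(g_{F,z}(u))_{u\in U}$ is constant on it.
By Lemma~\ref{lem:cells}, the number of cells is at most
\[
\left(20s\,(2kmD)^{C_0d}(2D)^{C_0d}\right)^{krd}=\exp(O(kd^2L)),
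\]
where we used $k\le s$. The values of $g_{F,z}$ lie in $\{0,\ldots,k\}$, so the
choice of $\theta$ contributes a further factor of at most $k+1$.
\end{proof}

\subsection{Validating all descriptions}
We now hold the positions of a description fixed and test it on the remaining
positions.

\begin{lemma}[Validation]\label{lem:validate}
Let $0<\beta<1$. With probability at least $1-1/s$ over the sample, every
position list $F$ of length $k\le s$ and every $A\in\calA_F$ satisfy
\[
(1-\beta)\mu(A)\le\hat\mu(A)+\frac{C_2kd^2L}{\beta s}.
\]
\end{lemma}
\begin{proof}
Fix $F$ and condition on $(v_i)_{i\in P}$. This fixes $\calA_F$. The other
$n=s-|P|\ge s-kr$ variables are still independent with distribution $\mu$.
Apply~\eqref{eq:vc} to them, with $\delta=s^{-(r+1)k}$ and with $\Pi$ from
Lemma~\ref{lem:count}. With probability at least $1-\delta$, every
$A\in\calA_F$ satisfies
\[
(1-\beta)s\mu(A)\le kr+s\hat\mu(A)+
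\frac{C_1kd^2L+\ln4+(r+1)k\ln s}{\beta}.
\]
If $n=0$, this holds trivially. Dividing by $s$ gives the stated inequality.
There are at most $s^{(r-1)k}$ position lists of length $k$, so the total
failure probability is at most $\sum_{k\ge1}s^{-2k}\le1/s$.
\end{proof}

Integrating over the scales gives the estimate we wanted.

\begin{lemma}[Inserting a fresh variable]\label{lem:fresh}
Let $0<\beta\le1$. With probability at least $1-1/s$ over the sample, every
labeling $x$ satisfies
\[
\E_{u\sim\mu}f_x(u)\le(1+\beta)\cost(x)+\frac{C_3d^3L^3}{\beta^3s}.
\]
\end{lemma}
\begin{proof}
Put $b=\beta/3$ and assume the event of Lemma~\ref{lem:validate} with parameter
$b$. Fix $x$. We claim that, for a constant $C_4$ and all $\gamma\in(0,1]$,
\begin{equation}\label{eq:scale}
(1-b)\,\mu\{f_x>(1+b)\gamma\}\le\hat\mu\{f_x>\gamma\}
+\frac{C_4d^3L^2}{b^3\gamma s}.
\end{equation}
Apply Lemma~\ref{lem:encode} with parameters $b$ and $\gamma$. Its length
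satisfies $k\le33(r+4)dL/(b^2\gamma)$. If $k\le s$, the two lemmas bound the left
side by $\hat\mu\{f_x>\gamma\}+2/s+C_2kd^2L/(bs)$, which gives~\eqref{eq:scale}.
If $k>s$ and $C_4\ge33(r+4)$, the last term of~\eqref{eq:scale} exceeds one, so
the claim holds in this case too.

Integrate over $\gamma$. On $[1/s,1]$ use~\eqref{eq:scale}, and on $[0,1/s]$
bound the left side by one. Since $0\le f_x\le1$, we obtain
\[
\frac{1-b}{1+b}\,\E_{u\sim\mu}f_x(u)\le
\frac1s\sum_{i=1}^sf_x(v_i)+\frac1s+\frac{C_4d^3L^2\ln s}{b^3s}.
\]
The lemma follows from~\eqref{eq:empirical}, $\ln s\le L$, and
$(1+b)/(1-b)\le1+\beta$.
\end{proof}

\subsection{Growing the sample}
We will let the sample grow without bound. We first check that its optimum
cannot stay below that of the system.

\begin{lemma}\label{lem:limit}
Almost surely, $\liminf_{s\to\infty}\opt_s\ge\opt$.
\end{lemma}
\begin{proof}
Let $n_v$ be the number of positions $i\le s$ with $v_i=v$. Almost surely,
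$n_v/s\to\mu(v)>0$ for all $v$. Suppose all $n_v$ are positive, and take an
optimal labeling $x$ of the sample. Independently for each $v$, choose one of
its $n_v$ positions uniformly, and let $\lambda(v)$ be the label there.

A violated constraint of the sample involves $r$ distinct variables. In each of
its $r!$ orders, it contributes the product of their ratios $\mu(v)/n_v$ to the
expected cost of $\lambda$, and there are no other contributions. Thus
\[
\opt\le\Bigl(\max_v\frac{\mu(v)}{n_v}\Bigr)^rr!\binom sr\opt_s
\le\Bigl(\max_v\frac{s\mu(v)}{n_v}\Bigr)^r\opt_s.
\]
The factor in front of $\opt_s$ tends to one.
\end{proof}

\begin{theorem}[Sampling over the reals]\label{thm:sampling}
Let $t\ge\max\{r,3\}$, $0<\beta\le1$, and $\eta\ge0$. If
$\Pr[\opt_t\le\eta]\ge1/10$, then
\[
\opt\le(1+\beta)\eta+\frac{C_5d^3\ln^3(tmD)}{\beta^3t}.
\]
\end{theorem}
\begin{proof}
Let $\calE$ be the event $\opt_t\le\eta$. For $s\ge t$, put
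\[
a_s=\E[\opt_s\mid\calE],\qquad
\beta_s=\frac{\beta}{14r}\left(\frac ts\right)^{1/6}.
\]
Then $a_t\le\eta$.

\paragraph{Step 1: add one variable.}
Choose an optimal labeling $x$ of the first $s$ positions as a function of
$v_1,\ldots,v_s$. Keep these labels and give $v_{s+1}$ its best label. The new
position belongs to a fraction $r/(s+1)$ of the $r$-subsets of $[s+1]$. Hence
\[
\opt_{s+1}\le\Bigl(1-\frac r{s+1}\Bigr)\opt_s+\frac r{s+1}f_x(v_{s+1}).
\]
The event $\calE$ depends only on the first $t$ positions. Given $\calE$ and
$v_1,\ldots,v_s$, the variable $v_{s+1}$ therefore has distribution $\mu$. Given
$\calE$, the conclusion of Lemma~\ref{lem:fresh} with parameter $\beta_s$ fails
with probability at most $10/s$. When it fails, we use $f_x\le1$. Thus
\[
\E[f_x(v_{s+1})\mid\calE]\le(1+\beta_s)a_s+\frac{C_3d^3L_s^3}{\beta_s^3s}
+\frac{10}s,
\]
and so
\begin{equation}\label{eq:step}
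a_{s+1}\le\Bigl(1+\frac{r\beta_s}{s}\Bigr)a_s
+\frac{C_6d^3L_s^3}{\beta^3\,t^{1/2}s^{3/2}}.
\end{equation}

\paragraph{Step 2: add up the losses.}
We have $\sum_{s\ge t}s^{-7/6}\le7t^{-1/6}$, and hence
$\sum_{s\ge t}r\beta_s/s\le\beta/2$. The product of all the multipliers
in~\eqref{eq:step} is therefore at most $e^{\beta/2}\le1+\beta$. For
$2^jt\le s<2^{j+1}t$ we have $L_s\le(j+2)L_t$. Consequently,
\[
\sum_{s\ge t}\frac{L_s^3}{t^{1/2}s^{3/2}}
\le\frac{L_t^3}{t}\sum_{j\ge0}(j+2)^32^{-j/2}=O\!\left(\frac{L_t^3}t\right).
\]
Iterating~\eqref{eq:step} gives $a_s\le(1+\beta)\eta+C_5d^3L_t^3/(\beta^3t)$ for
all $s\ge t$.

\paragraph{Step 3: pass to the limit.}
Since $\calE$ has positive probability, Lemma~\ref{lem:limit} remains true after
conditioning on it. Fatou's lemma gives $\opt\le\liminf_sa_s$, which proves the
theorem.
\end{proof}

\subsection{The tester}
Theorem~\ref{thm:sampling} shows that a sample of a far input is itself far. The
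tester therefore needs to read only some of the constraints in the sample.

\begin{proof}[Proof of Theorems~\ref{thm:semi} and~\ref{thm:sign}]
Use the systems of Section~\ref{sec:background}, and choose
$t=O(d^3\Lambda^3/\eps)$ so that $t\ge\max\{r,3\}$ and
$C_5d^3\ln^3(tmD)/t<\eps/4$. Put
\[
q=\left\lceil\frac8\eps\bigl(dt\ln(10t^rmD)+\ln10\bigr)\right\rceil
=O\!\left(\frac{d^4\Lambda^4}{\eps^2}\right).
\]
The tester draws $v_1,\ldots,v_t$ from $\mu$ and draws $q$ independent uniform
$r$-subsets of $[t]$. It queries the constraints on these subsets. It accepts
exactly when some labeling of the sample satisfies all of them. The tester is
nonadaptive, and it always accepts if $\opt=0$.

Now let the input be $\eps$-far, so that $\opt\ge\eps/2$. The conclusion of
Theorem~\ref{thm:sampling} is false for $\beta=1$ and $\eta=\eps/8$. Hence
$\opt_t>\eps/8$ with probability more than $9/10$. A sample that induces a member
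of $\calP$ has $\opt_t=0$, so this proves the first item of
Theorem~\ref{thm:semi}.

Fix a sample with $\opt_t>\eps/8$. By Lemma~\ref{lem:cells}, its labelings
produce at most $(10t^rmD)^{dt}$ different sets of violated constraints. The
queries miss any one such set with probability at most $e^{-\eps q/8}$. By the
choice of $q$, they meet all of these sets with probability at least $9/10$, and
then the tester rejects. The overall rejection probability is at least $4/5$.
\end{proof}

The same theorem estimates the distance to a semialgebraic property, or to sign
rank at most $d$, since that distance is a fixed multiple of $\opt$.

\begin{corollary}[Distance estimation]\label{cor:estimate}
For some $t=O(d^3\Lambda^3/\eps^4)$, every system satisfies
$|\opt_t-\opt|\le\eps$ with probability at least $4/5$.
\end{corollary}
\begin{proof}
If $\opt\ge\eps$, apply Theorem~\ref{thm:sampling} with $\eta=\opt-\eps$ and
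$\beta=\eps/2$. We have $(1+\beta)\eta\le\opt-\eps/2$, and the last term is below
$\eps/2$ for a suitable $t$ of the stated size. So
$\Pr[\opt_t<\opt-\eps]\le1/10$. This is also true if $\opt<\eps$.

For the other direction, restrict an optimal labeling of $V$ to the sample. Its
cost has mean $\opt$. Its variance is at most $r^2/t$, because disjoint sets of
positions give independent terms. Chebyshev's inequality gives
$\Pr[\opt_t>\opt+\eps]\le r^2/(t\eps^2)\le1/10$.
\end{proof}

\section{Sparse completions and the query lower bound}
We view a set of matrix positions as a bipartite graph on the rows and columns.
A graph is \emph{$k$-degenerate} if each nonempty subgraph has a vertex of degree
at most $k$. Equivalently, its vertices can be ordered so that each has at most
$k$ earlier neighbors.

\begin{lemma}\label{lem:degenerate}
If the negative entries of a sign matrix form a $k$-degenerate graph, its sign
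rank is at most $4k+2$.
\end{lemma}
\begin{proof}
Number the rows and columns together by distinct positive integers, in such an
order. For each vertex $v$, define
\[
P_v(z)=\prod_{u}\bigl((z-u)^2-\tfrac14\bigr),
\]
where $u$ ranges over the earlier neighbors of $v$. This polynomial has degree
at most $2k$. It is negative at these neighbors and positive at all other
integers. Consider the real matrix whose entry in row $i$ and column $j$ is
\[
K^iP_i(j)+K^jP_j(i).
\]
Each summand defines a matrix of rank at most $2k+1$. For large $K$, the summand
belonging to the later of $i$ and $j$ determines the sign. That summand is
negative exactly when $i$ and $j$ are adjacent.
\end{proof}

\begin{lemma}\label{lem:forests}
Let $Q$ be a set of $q$ positions, and let $W$ contain each position of $Q$
independently with probability $p$. If $h\ge1$ is an integer and
$q\le h^2/(4p^2)$, then $W$ is $(3h-2)$-degenerate with probability at least
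$11/12$.
\end{lemma}
\begin{proof}
Give each edge of $W$ one of $h$ colors, uniformly and independently. A cycle of
length $2\ell$ is determined by listing every second edge in order, so $Q$ has
at most $q^\ell$ such cycles. The expected number of monochromatic cycles in $W$
is therefore at most
\[
h\sum_{\ell\ge2}q^\ell(p/h)^{2\ell}\le h\sum_{\ell\ge2}4^{-\ell}=\frac h{12}.
\]
With probability at least $11/12$ there are at most $h-1$ of them. Deleting an
edge from each leaves a union of $h$ forests. Every subgraph of this union has
average degree below $2h$, so the union is $(2h-1)$-degenerate. Restoring the
deleted edges raises each degree by at most $h-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signlower}]
Let each entry of $M$ be $-1$ independently with probability $p=4\eps\le1/2$.
Each entry differs from that of a fixed sign matrix with probability at least
$p$. By Lemma~\ref{lem:chernoff}, there are fewer than $\eps N^2$ differences
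with probability at most $e^{-\eps N^2/2}$. By Lemma~\ref{lem:cells}, at most
$(20N^2)^{2Nd}$ matrices have sign rank at most $d$. For large $N$, the matrix
$M$ is thus $\eps$-far with probability at least $0.99$. A tester must reject it
with probability at least $0.66$.

Put $h=\lfloor(d+6)/12\rfloor\ge d/17$, and suppose the tester makes at most
$h^2/(4p^2)$ queries. Fix its seed, which fixes its query set. Complete the
answers by writing $+1$ in every position not queried. By
Lemmas~\ref{lem:forests} and~\ref{lem:degenerate}, with probability at least
$11/12$ this completion has sign rank at most $12h-6\le d$. Averaging over
seeds, the tester rejects with probability at most $1/12$, a contradiction. It
must make more than $h^2/(64\eps^2)=\Omega(d^2/\eps^2)$ queries.
\end{proof}

\section{A matching lower bound on the sample size}
\subsection{Equations hidden in digits}
We first construct a system that is far from satisfiable although large samples
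of it are satisfiable.

\begin{lemma}\label{lem:hard}
Let $k\ge1$ and $R\ge2$ be integers, and let $N\ge k^6$ be a multiple of $k$.
There is a system of arity two on $n=2NR$ variables, with uniform $\mu$, labels
in $\R^{2k}$, $D=1$, and $m=O(k^{12})$, such that:
\begin{enumerate}
\item $\opt\ge1/(4R)$;
\item for $t=\lfloor k^3R/100\rfloor$, with probability at least $0.95$ some
labeling of the variables satisfies all constraints among $t$ independent
uniform variables.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a prime $p$ between $100k^3$ and $200k^3$, and put $B=k^2p^3$. For each
$i\in[N]$, we will choose vectors $a_i,b_i,e_i\in\{0,\ldots,p-1\}^k$. For
$j\in[2k]$, let $\omega_j=(1,j,\ldots,j^{k-1})$. Any $k$ of the vectors
$\omega_j$ are linearly independent over $\R$.

There are $2N$ \emph{equation variables} $(i,\sigma)$, with $i\in[N]$ and
$\sigma\in\{0,1\}$. We read their labels as pairs $(y,z)\in\R^k\times\R^k$. The
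other $n-2N\ge n/2$ variables are \emph{storage variables}, divided equally into
types $j\in[2k]$. We use only the first $k$ coordinates $w$ of their labels. The
constraint between $(i,\sigma)$ and a storage variable of type $j$ is satisfied
when all of the following hold:
\begin{gather}
\langle a_i,w\rangle=\langle y,\omega_j\rangle,\label{eq:c1}\\
z\in\{0,\ldots,B-1\}^k\quad\text{and}\quad
\langle y,b_i\rangle=\sum_{h=1}^kz_hB^{h-1},\label{eq:c2}\\
\langle z,e_i\rangle\equiv\sigma\pmod p.\label{eq:c3}
\end{gather}
These conditions are determined by the signs of the $kB$ polynomials $z_h-\ell$,
for $0\le\ell<B$, and of two more polynomials of degree at most one. All other
constraints are always satisfied.

\paragraph{The system is far.}
Fix a labeling and an index $i$. Suppose storage variables of $k$ different
types each satisfy their constraints with both $(i,0)$ and $(i,1)$.
By~\eqref{eq:c1}, these two variables have the same $y$. By~\eqref{eq:c2}, they
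have the same $z$. This contradicts~\eqref{eq:c3}. So at least half of the
storage variables violate a constraint with $(i,0)$ or $(i,1)$. Summing over
$i$ gives at least $Nn/4$ violated unordered pairs, and
$\opt\ge N/(2n)=1/(4R)$. This holds for every choice of the vectors.

\paragraph{A sample is satisfiable.}
Choose all $a_i,b_i,e_i$ independently and uniformly. The expected number of
sampled equation variables is $t/R\le k^3/100$. So there are more than $k^3$
with probability at most $0.01$. Two of them share an index $i$ with probability
at most $t^2/(NR^2)\le0.01$. Suppose neither event occurs.

Expose the tensors $a_i\otimes b_i\otimes e_i\in\mathbb F_p^{k^3}$ of the sampled
indices one at a time. The earlier tensors lie in the kernel of some nonzero
linear functional. Its value at the next tensor is a nonzero polynomial of
degree three in uniform elements of $\mathbb F_p$. By the Schwartz--Zippel lemma,
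it vanishes with probability at most $3/p$. The tensors are therefore linearly
independent except with probability $3k^3/p\le0.03$.

When they are independent, we can solve for matrices
$T_1,\ldots,T_k\in\{0,\ldots,p-1\}^{k\times k}$ such that
\[
\sum_{h=1}^k(e_i)_h\,a_i^{\mathsf T}T_hb_i\equiv\sigma\pmod p
\]
for every sampled $(i,\sigma)$. Form the integer matrix $W=\sum_hB^{h-1}T_h$.
Give the storage variables of type $j$ the vector $w=W\omega_j$. Give
$(i,\sigma)$ the label
\[
y=W^{\mathsf T}a_i,\qquad z_h=a_i^{\mathsf T}T_hb_i\in\{0,\ldots,B-1\}.
\]
Both sides of~\eqref{eq:c1} equal $a_i^{\mathsf T}W\omega_j$. Both sides of the
equation in~\eqref{eq:c2} equal $a_i^{\mathsf T}Wb_i$. For sampled variables,
\eqref{eq:c3} holds by the choice of the $T_h$. The total failure probability is
at most $0.05$. By averaging, this remains so for some fixed choice of the
vectors.
\end{proof}

\subsection{From the system to a graph property}
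In a graph property, one rule must serve for all pairs of vertices. We therefore
let each label name the variable that it stands for. A random graph makes false
names expensive.

\begin{proof}[Proof of Theorem~\ref{thm:semilower}]
Put $k=\lfloor(d-1)/2\rfloor$ and $R=\lfloor1/(640\eps)\rfloor\ge2$. Let
$N=Ck^6R$ for a large absolute integer $C$. Take the system of
Lemma~\ref{lem:hard}, with variable set $[n]$ and constraints $c_{uv}$.

\paragraph{Step 1: define the property.}
Let $\Gamma$ be a uniformly random graph on $[n]$, with adjacency bits
$\Gamma_{uv}$ and $\Gamma_{uu}=0$. A label is a pair
$(\xi,x)\in\R\times\R^{2k}$, with one unused coordinate added if $d=2k+2$. Its
\emph{name} is $\xi$ if $\xi\in[n]$, and is $1$ otherwise. For labels $(\xi,x)$
and $(\xi',x')$ with names $u$ and $v$, define
\[
\Phi=\Gamma_{uv}\oplus c_{uv}(x,x').
\]
This rule is symmetric. It is determined by $2n+n^2m=(d/\eps)^{O(1)}$
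polynomials of degree at most one. Let $\calP$ be the property it defines.

\paragraph{Step 2: the graph $\Gamma$ is far from $\calP$.}
A labeling of $[n]$ gives names $\pi:[n]\to[n]$ and vectors $x_u$. The resulting
graph $H$ has
\[
H_{uv}=\Gamma_{\pi(u)\pi(v)}\oplus Z_{uv},\qquad
Z_{uv}=c_{\pi(u)\pi(v)}(x_u,x_v).
\]
Put $\delta=1/(16R)$. Suppose first that $\pi$ moves fewer than $\delta n$
vertices. The vectors $x_u$ violate at least $n^2/(8R)=2\delta n^2$ unordered
pairs of the original system. At least $\delta n^2$ of these pairs consist of
two fixed points of $\pi$, and on each of them $H$ differs from $\Gamma$.

Now fix a pair $(\pi,Z)$ in which $\pi$ moves at least $\delta n$ vertices. If
$u$ is moved and $v\notin\{u,\pi(u)\}$, the pair $e=\{u,v\}$ has $\pi(e)\ne e$.
There are at least $\delta n(n-2)/2$ such pairs. Mark each pair of vertices
independently with probability $1/2$, and keep such a pair $e$ if it is marked
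and $\pi(e)$ is not a marked pair. Each is kept with probability at least $1/4$.
So there is a set $E_0$, depending only on $\pi$, with
$|E_0|\ge\delta n^2/10$ and $\pi(e)\notin E_0$ for all $e\in E_0$.

Condition on the bits of $\Gamma$ outside $E_0$. This fixes $H$ on $E_0$, while
the bits of $\Gamma$ on $E_0$ remain independent and fair. By
Lemma~\ref{lem:chernoff}, the two graphs differ on fewer than $\delta n^2/40$
pairs with probability at most $e^{-\delta n^2/160}=e^{-Nn/1280}$.

The set of possible pairs $(\pi,Z)$ does not depend on $\Gamma$. By
Lemma~\ref{lem:cells}, its size is at most
$n^n(10n^2m)^{2kn}=e^{O(kn\log N)}$. Since $k\le N^{1/6}$ and $N\ge C$, the union
bound is below one for large $C$. We may thus fix $\Gamma$ so that it differs
from every member of $\calP$ on at least $\delta n^2/40\ge\eps n^2$ pairs.

\paragraph{Step 3: few vertices give no reason to reject.}
Obtain $G$ by replacing each vertex of $\Gamma$ with $h$ nonadjacent copies, for
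a large $h$. Take any member of $\calP$ on $V(G)$ and restrict it to one random
copy of each vertex. The restriction lies in $\calP$, so it differs from $\Gamma$
on at least $\eps n^2$ pairs. Each pair is retained with probability at most
$h^{-2}$. Hence $G$ is $\eps$-far from $\calP$.

Present $G$ with its vertices randomly permuted to a tester that inspects at
most $t=\lfloor k^3R/100\rfloor$ vertices. Each new vertex it touches is uniform
among those not yet touched, even if the tester is adaptive. For large $h$, the
corresponding variables are within total variation distance $0.01$ of
independent uniform variables. By Lemma~\ref{lem:hard}, with probability at
least $0.94$ some labeling $(x_u)$ satisfies all constraints among them. Give
every copy of $u$ the label $(u,x_u)$. This defines a member of $\calP$ that
agrees with $G$ on the inspected vertices, so a one-sided tester accepts. A
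correct tester must therefore inspect more than
$k^3R/100=\Omega(d^3/\eps)$ vertices.
\end{proof}

\section{Comparison and remaining questions}
Table~\ref{tab:results} places our upper and lower bounds side by side.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{@{}llll@{}}
\toprule
Property & Resource & Upper bound & Lower bound\\
\midrule
Semialgebraic, worst case & Vertices & $\tilde O(d^3/\eps)$ & $\Omega(d^3/\eps)$\\
Sign rank at most $d$ & Nonadaptive queries & $\tilde O(d^4/\eps^2)$ & $\Omega(d^2/\eps^2)$\\
\bottomrule
\end{tabular}
\caption{One-sided testing in dimension $d$.}\label{tab:results}
\end{table}

The worst-case sample size for semialgebraic graph properties is now known up to
logarithmic factors. For sign rank, the nonadaptive one-sided query complexity
is polynomial and its exponent of $1/\eps$ is known, but we have not determined
its exponent of $d$.

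This suggests three questions. First, where between $2$ and $4$ does that
exponent lie? Lemma~\ref{lem:count} charges about $d$ bits for each real
parameter. Lemma~\ref{lem:hard} shows that general constraints can read this
many, but signs of inner products may not be able to. Second, can an adaptive
tester for sign rank make $\eps^{-2+c}$ queries, for some $c>0$ and every fixed
$d$? Third, which powers of $\log(1/\eps)$ are needed for particular
semialgebraic properties, such as interval graphs or unit disk graphs?

\end{document}
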